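\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}

\theoremstyle{plain}
\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem,name=Lemma]{lemma}
\declaretheorem[numberlike=theorem,name=Proposition]{proposition}
\theoremstyle{remark}
\declaretheorem[name=Remark,numberwithin=section]{remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
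\newcommand{\cO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}

\title{Rigid Threefolds and the Integral Hodge Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct rigid smooth projective threefolds on which the integral Hodge conjecture fails. We prove that every finite abelian group embeds in the group of Hodge classes modulo classes of curves on some compact three-dimensional ball quotient of Picard number one. The conjecture then fails for every K\"ahler manifold of the same homotopy type. We also construct rigid counterexamples which are simply connected and have torsion-free cohomology.
\end{abstract}

\maketitle

\section{Introduction}

On a smooth complex projective threefold $X$, every curve has a class in $H^4(X,\Z)\cong H_2(X,\Z)$, and this class is a Hodge class. Let $Z(X)$ be the group of integral Hodge classes of degree four modulo the subgroup generated by curves. It is a finite group, and the \emph{integral Hodge conjecture} for $X$ is the statement that it vanishes. The group $Z(X)$ can change when $X$ moves in a family, so one may ask whether every threefold has a deformation which satisfies the conjecture. In particular, does the conjecture hold for \emph{rigid} threefolds, those which are isomorphic to all of their small deformations? In this paper, we show that the answer to both questions is no.

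The questions come from comparing the two classical kinds of counterexample. The obstructions of Atiyah and Hirzebruch \cite{AH}, refined by Totaro \cite{Totaro97} using complex cobordism, are topological and survive every deformation. They say nothing about threefolds, since every class in $H_2$ is represented by a continuous map from a Riemann surface. Koll\'ar \cite{Kollar} showed that $Z(X)\neq 0$ for very general hypersurfaces in $\bP^4$ of suitable degree. As Soul\'e and Voisin \cite{SV} point out, this failure is not topological: it disappears, for example, when the hypersurface contains a line. Later counterexamples among threefolds, such as those in \cite{BO,CT,OS,Alexandrou}, also belong to families of positive dimension. So do the hypersurfaces over $\Q$ found by Totaro \cite{Totaro13}, using a method of Hassett and Tschinkel, and by Paulsen \cite{Paulsen}. We know of no rigid counterexample of dimension three in the literature.

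Our main theorem shows that the homotopy type of a threefold can force the conjecture to fail, at any given primes and by as much as we like.

\begin{restatable}{theorem}{thmball}\label{ball}
Let $A$ be a finite abelian group. There is a smooth projective threefold $X$ with $b_2(X)=1$, whose universal cover is the unit ball in $\C^3$, such that $Z(X)$ has a subgroup isomorphic to $A$ generated by torsion classes of $H^4(X,\Z)$. The threefold $X$ is rigid, and $Z(X')\cong Z(X)$ for every compact K\"ahler manifold $X'$ homotopy equivalent to $X$.
\end{restatable}

The usual way to show that a class on a threefold is not algebraic is to degenerate the threefold. A rigid variety has no moduli in which to degenerate, but it can have bad reduction at a prime. We take $X$ to be $p$-adically uniformized, like Mumford's fake projective plane \cite{Mumford}. It then has \'etale covers with abelian Galois group $G$ which split over each component of the special fiber, and this forces every curve to have class zero in $H_2(G,\Z)$. The use of covers which split on a degeneration is due to Gabber; see Colliot-Th\'el\`ene \cite{CT} and the related argument of Benoist and Ottem \cite{BO}. Those papers concern products with a curve, where the K\"unneth formula provides nonzero classes. For a ball quotient, we have to show that $H_2(X,\Z)\to H_2(G,\Z)$ has large image. We do this by combining the congruence subgroup property for the $p$-adic lattice with the action of Frobenius on the first cohomology of the cover.

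The proof of Theorem \ref{ball} depends on the fundamental group and produces torsion classes. Our second theorem shows that a rigid counterexample needs neither.

\begin{restatable}{theorem}{thmsc}\label{simplyconnected}
There is a rigid, simply connected, smooth projective threefold $Y$ such that $H^*(Y,\Z)$ is torsion-free and $Z(Y)\neq 0$.
\end{restatable}

We obtain $Y$ by blowing up one of the hypersurfaces of \cite{Totaro13} so as to remove all of its deformations. Incidence conditions in the plane were used to control deformations by Paranjape \cite{Paranjape} and Vakil \cite{Vakil}, and we apply the same idea inside exceptional divisors. The threefold $Y$ is not minimal. We do not know whether a rigid counterexample can be both simply connected and minimal.

Varieties are over $\C$ unless we say otherwise.

\section{Quotients of Drinfeld's Symmetric Space}\label{drinfeld}

This section recalls the facts we need about $p$-adic uniformization and describes the first cohomology of the resulting threefolds. The construction is due to Mustafin \cite{Mustafin} and Kurihara \cite{Kurihara}; see also \cite{Varshavsky}.

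Fix a prime $p$ and an isomorphism of fields $\Qbar_p\cong\C$. Let $\cB$ be the Bruhat--Tits building of $\SL_4(\Q_p)$, a contractible simplicial complex of dimension three. Each vertex has a type in $\Z/4$. Adjacent vertices have different types, and $\SL_4(\Q_p)$ preserves types.

Drinfeld's symmetric space of dimension three has a strictly semistable formal model $\widehat\Omega$ over $\Z_p$, on which $\PGL_4(\Q_p)$ acts. The components $D_v$ of the special fiber are indexed by the vertices of $\cB$, and each is an iterated blowup of $\bP^3_{\F_p}$ along smooth centers. A set of components meets exactly when the corresponding vertices form a simplex, and the intersection is then smooth and geometrically connected over $\F_p$.

Let $\Gamma\subset\SL_4(\Q_p)$ be a torsion-free discrete cocompact subgroup. It embeds in $\PGL_4(\Q_p)$ and acts freely on the vertices of $\cB$. Since it preserves types, a vertex $v$ is neither equal nor adjacent to $\gamma v$ for $\gamma\neq1$. Therefore $\widehat\Omega\to\Gamma\backslash\widehat\Omega$ is a local isomorphism in the Zariski topology, and it embeds each $D_v$.

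\begin{theorem}\label{uniformization}
The quotient $\Gamma\backslash\widehat\Omega$ is the formal completion of a projective, strictly semistable scheme $\cM_\Gamma$ over $\Z_p$. The threefold $X_\Gamma=\cM_\Gamma\otimes_{\Z_p}\C$ is smooth and connected, its universal cover is the unit ball in $\C^3$, and
\[ b_1(X_\Gamma)=0,\qquad b_2(X_\Gamma)=1. \]
\end{theorem}
\begin{proof}
The algebraization and the ampleness of the canonical bundle are proved in \cite{Mustafin,Kurihara}. By \cite{Kurihara}, the Chern numbers of $X_\Gamma$ are proportional to those of $\bP^3$, so $X_\Gamma$ is a ball quotient by Yau's theorem \cite{Yau}. Schneider and Stuhler \cite[\S5]{SS} show that outside the middle degree, the Betti numbers of $X_\Gamma$ are those of $\bP^3$.
\end{proof}

If $\Gamma'\subset\Gamma$ is a normal subgroup of finite index, then $\cM_{\Gamma'}\to\cM_\Gamma$ is an \'etale torsor under the constant group $\Gamma/\Gamma'$. On the special fiber, this torsor is locally trivial in the Zariski topology. As $\Gamma'$ varies, these covers define a surjection
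\begin{equation}\label{pione}
\pi_1^{\text{\'et}}(X_\Gamma)\longrightarrow\widehat\Gamma
\end{equation}
onto the profinite completion of $\Gamma$. In particular, $\Hom(\Gamma,\Z/n)$ is a subgroup of $H^1(X_\Gamma,\Z/n)$.

The group $\Gal(\Qbar_p/\Q_p)$ acts on $H^1(X_\Gamma,\Z/n)$ through its identification with \'etale cohomology. Fix a lift $\phi\in\Gal(\Qbar_p/\Q_p)$ of the geometric Frobenius. For $n$ prime to $p$, it acts on $\Z/n(-1)$ as multiplication by $p$.

\begin{proposition}\label{frobenius}
Let $n$ be prime to $p$. For every $f\in H^1(X_\Gamma,\Z/n)$, the class $\phi f-pf$ lies in $\Hom(\Gamma,\Z/n)$.
\end{proposition}
\begin{proof}
Let $M_0$ be the geometric special fiber of $\cM_\Gamma$. The spectral sequence of nearby cycles gives a Galois-equivariant exact sequence
\[ 0\to H^1(M_0,\Z/n)\to H^1(X_\Gamma,\Z/n)\to H^0(M_0,R^1\psi\,\Z/n). \]
The components of $M_0$ are smooth projective rational varieties, so their first cohomology vanishes. The Mayer--Vietoris spectral sequence then identifies $H^1(M_0,\Z/n)$ with the first cohomology of the dual complex $\Gamma\backslash\cB$, which is $\Hom(\Gamma,\Z/n)$. The covers given by subgroups of $\Gamma$ extend over $\cM_\Gamma$, so the first term of the sequence is exactly the subgroup defined by \eqref{pione}.

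It remains to see that $\phi$ acts on the last term as multiplication by $p$. Since $\cM_\Gamma$ is strictly semistable, we have by \cite[\S3]{Illusie}
\[ (R^1\psi\,\Z/n)(1)\cong\coker\Bigl(\Z/n\to\bigoplus_v(\Z/n)_{D_v}\Bigr), \]
where $v$ runs over the vertices of $\Gamma\backslash\cB$. Orient the edges $e$ of $\Gamma\backslash\cB$, and let $D_e$ be the corresponding double surfaces. Taking differences along edges embeds the cokernel in $\bigoplus_e(\Z/n)_{D_e}$. Each $D_e$ is defined over $\F_p$ and geometrically connected, so the Galois group acts trivially on the global sections of this sheaf. Undoing the twist gives the claim.
\end{proof}

\section{Lattices from Hermitian Forms}\label{lattices}

We next choose the group $\Gamma$, together with a finite abelian quotient of it.

Let $E$ be an imaginary quadratic field in which $p$ splits, and let $\bH$ be the special unitary group over $\Q$ of the form $x_1\bar x_1+\dots+x_4\bar x_4$ on $E^4$. The group $\bH(\R)$ is compact, and $\bH(\Q_\ell)\cong\SL_4(\Q_\ell)$ for each prime $\ell$ which splits in $E$. Let $U=\prod_{\ell\neq p}U_\ell$ be a compact open subgroup of the points of $\bH$ over the finite adeles away from $p$. Then
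\[ \Gamma_U=\bH(\Q)\cap U \]
is a discrete cocompact subgroup of $\SL_4(\Q_p)$. By strong approximation, it is dense in $U$, so we have an exact sequence
\[ 1\to C\to\widehat{\Gamma_U}\to U\to1. \]
The group $C$ is the \emph{congruence kernel} of $\bH$ for $S=\{\infty,p\}$. It does not depend on $U$.

\begin{theorem}\label{csp}
The group $C$ is finite.
\end{theorem}
\begin{proof}
For the special unitary group of a nondegenerate hermitian form in at least four variables over a quadratic extension of a number field, the $S$-congruence kernel is central when the $S$-rank is at least two \cite[Theorem 9.24]{PR}. A central congruence kernel is finite \cite[Theorem 9.15]{PR}. The $S$-rank of $\bH$ is three.
\end{proof}

Write $c=|C|$. Let $N$ be a positive integer prime to $p$, and let $r\geq2$. By the Chebotarev density theorem, there are distinct odd primes $\ell_0,\dots,\ell_r$, different from $p$, which split in $E$ and are congruent to $1$ modulo $N$. Let $U_{\ell_0}$ be the kernel of $\SL_4(\Z_{\ell_0})\to\SL_4(\F_{\ell_0})$, which is torsion-free. For $1\leq i\leq r$, let $U_{\ell_i}\subset\SL_4(\Z_{\ell_i})$ consist of the matrices which are upper triangular modulo $\ell_i$. The first diagonal entry gives a surjection
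\[ \chi_i:U_{\ell_i}\to\F_{\ell_i}^\times\to\Z/N. \]
Choose the other factors of $U$ arbitrarily, and put $\Gamma=\Gamma_U$. This group is torsion-free, and we have a surjection
\[ \chi=(\chi_1,\dots,\chi_r):\Gamma\to G=(\Z/N)^r. \]
Let $\Gamma'$ be its kernel.

A $G$-invariant homomorphism $f:\Gamma'\to\Z/n$ defines a central extension of $G$ by $\Z/n$. We write
\[ \beta(f):\textstyle\bigwedge^2G\to\Z/n,\qquad a\wedge b\mapsto f([\tilde a,\tilde b]) \]
for its commutator pairing, where $\tilde a,\tilde b\in\Gamma$ are lifts of $a,b$.

\begin{lemma}\label{commutator}
For every $f\in\Hom(\Gamma',\Z/n)^G$, we have $c\,\beta(f)=0$.
\end{lemma}
\begin{proof}
Both $\chi$ and $f$ extend continuously to profinite completions, so we may compute $\beta(f)$ using lifts in $\widehat\Gamma$. Choose $u_i\in U_{\ell_i}$ with $\chi_i(u_i)=1$, and regard it as an element of $U$ whose other components are trivial. Lift it to $\tilde u_i\in\widehat\Gamma$. The $\tilde u_i$ map to the standard basis of $G$. The $u_i$ commute with one another, so $[\tilde u_i,\tilde u_j]$ lies in $C$, and its order divides $c$.
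\end{proof}

\section{Proof of the Theorem on Ball Quotients}

We keep the notation of Section \ref{lattices}, and set $X=X_\Gamma$ and $\widetilde X=X_{\Gamma'}$. The $G$-cover $\widetilde X\to X$ induces a homomorphism
\[ h:H_2(X,\Z)\to H_2(G,\Z)=\textstyle\bigwedge^2G. \]
The target is a free $\Z/N$-module of rank $\binom r2$. If we view $\chi_i$ as a class in $H^1(X,\Z/N)$, then the coordinates of $h(\xi)$ are the numbers $\langle\chi_i\cup\chi_j,\xi\rangle$ for $i<j$.

The first step is to show that $h$ is an obstruction to algebraicity.

\begin{proposition}\label{curves}
If $B\subset X$ is an integral curve, then $h([B])=0$.
\end{proposition}
\begin{proof}
Since we have identified $\C$ with $\Qbar_p$, the curve $B$ is defined over a finite extension $L$ of $\Q_p$. Let $R\subset\Qbar_p$ be the strict henselization of $\cO_L$, and let $B_R$ be the closure of $B$ in $\cM_\Gamma\otimes R$. It is proper and flat over $R$, so its special fiber $B_0$ has dimension one.

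The classes $\chi_i$ extend to $H^1_{\text{\'et}}(\cM_\Gamma,\Z/N)$, since they are defined by the torsor $\cM_{\Gamma'}\to\cM_\Gamma$. The pullback of this torsor to a reduced irreducible component $B'$ of $B_0$ is Zariski locally trivial. As $B'$ is irreducible and $G$ is constant, it is trivial. Hence $\chi_i\cup\chi_j$ vanishes on every $B'$. By proper base change, and because $B_0$ is a curve over an algebraically closed field, the restriction maps
\[ H^2_{\text{\'et}}(B_R,\Z/N)\to H^2_{\text{\'et}}(B_0,\Z/N)\to\bigoplus_{B'}H^2_{\text{\'et}}(B',\Z/N) \]
are isomorphisms. So $\chi_i\cup\chi_j$ vanishes on $B_R$, and therefore on its geometric generic fiber $B$.
\end{proof}

The second step is to bound the image of $h$ from below. The bound must be independent of $N$.

\begin{proposition}\label{image}
The image of $h$ contains $c(p-1)\bigwedge^2G$.
\end{proposition}
\begin{proof}
The homology spectral sequence of the cover $\widetilde X\to X$ gives an exact sequence
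\[ H_2(X,\Z)\xrightarrow{\ h\ }\textstyle\bigwedge^2G\xrightarrow{\ \delta\ }H_1(\widetilde X,\Z)_G. \]
With a suitable sign convention, $\delta(a\wedge b)$ is the class of the commutator of two lifts of $a$ and $b$ to $\pi_1(X)$. We have to show that $c(p-1)\delta=0$.

The group $H_1(\widetilde X,\Z)_G$ is finite by Theorem \ref{uniformization}, and the image of $\delta$ is killed by $N$, which is prime to $p$. It is therefore enough to show that $c(p-1)\,f\circ\delta=0$ for every $n$ prime to $p$ and every
\[ f\in\Hom(H_1(\widetilde X,\Z)_G,\Z/n)=H^1(\widetilde X,\Z/n)^G. \]

Up to sign, the map $f\mapsto f\circ\delta$ is the composite
\[ H^1(\widetilde X,\Z/n)^G\xrightarrow{\ d_2\ }H^2(G,\Z/n)\to\Hom(H_2(G,\Z),\Z/n), \]
where $d_2$ is the differential of the Hochschild--Serre spectral sequence. We can compute this differential in \'etale cohomology. The cover and the action of $G$ are defined over $\Q_p$, so $\phi$ acts on the spectral sequence, and it acts trivially on $H^2(G,\Z/n)$. Hence
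\[ (\phi f)\circ\delta=f\circ\delta. \]

Put $f'=\phi f-pf$. It is $G$-invariant, and by Proposition \ref{frobenius} applied to $\Gamma'$, it lies in $\Hom(\Gamma',\Z/n)$. The homomorphism \eqref{pione} is compatible with the maps to $G$, so $f'\circ\delta=\beta(f')$. By Lemma \ref{commutator},
\[ c(1-p)\,f\circ\delta=c\,f'\circ\delta=c\,\beta(f')=0.\qedhere \]
\end{proof}

We can now make our choices. Let $A$ be a finite abelian group of exponent $m$. Choose a prime $p$ not dividing $m$, and then the field $E$. These determine $c$. Let $k$ be the largest divisor of $c(p-1)$ which is prime to $p$, and put $N=mk$. Choose $r$ so large that $A$ embeds in $(\Z/m)^{s-1}$, where $s=\binom r2$. Since $p$ is invertible modulo $N$, Proposition \ref{image} shows that the image of $h$ contains
\[ k\textstyle\bigwedge^2G\cong(\Z/m)^s. \]

Let $T$ be the torsion subgroup of $H_2(X,\Z)$. Since $b_2(X)=1$, the group $H_2(X,\Z)/T$ is cyclic. Therefore $h(T)\cap k\bigwedge^2G$ is a subgroup of $(\Z/m)^s$ with cyclic quotient. By the theory of elementary divisors, it contains a copy of $(\Z/m)^{s-1}$, and hence a copy of $A$.

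Torsion classes are Hodge classes, so $T$ has an image $\overline T$ in $Z(X)$. By Proposition \ref{curves}, the map $h$ induces a surjection $\overline T\to h(T)$. Every subquotient of a finite abelian group is isomorphic to a subgroup of it, so $A$ embeds in $\overline T$.

Finally, a compact ball quotient of dimension at least two satisfies $H^1(X,T_X)=0$ by the theorem of Calabi and Vesentini \cite{CV}, so it is rigid. By Siu's theorem \cite{Siu}, a compact K\"ahler manifold $X'$ homotopy equivalent to it is biholomorphic either to $X$ or to the complex conjugate of $X$. Conjugating the complex structure preserves the group of Hodge classes and changes the class of each curve by a sign. Hence $Z(X')\cong Z(X)$.

This establishes the main theorem.
\thmball*

\begin{remark}
By Varshavsky's theorem \cite{Varshavsky}, these threefolds are arithmetic ball quotients, attached to division algebras of degree four over $E$. The proof uses the congruence subgroup property only for the $p$-adic lattice $\Gamma$. It assumes nothing about the congruence kernel of $\pi_1(X)$, and Proposition \ref{frobenius} is what allows us to pass from one group to the other.
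\end{remark}

\section{Simply Connected Threefolds}

We now turn to Theorem \ref{simplyconnected}. After recalling how blowups deform, we will show that every smooth hypersurface in $\bP^4$ defined over $\Qbar$ has a rigid blowup.

To check that a compact complex manifold is rigid, it is enough to consider deformations over smooth germs. Indeed, we can pull back an arbitrary deformation to a resolution of its reduced base, and the resolution is proper. So all deformations in this section are over a smooth germ, with parameter $t$, which we shrink when necessary.

\begin{theorem}\label{horikawa}
Let $V'$ be the blowup of a compact complex manifold $V$ along a closed submanifold $W$ of codimension at least two. Every deformation of $V'$ is the blowup of a deformation of $V$ along a deformation of $W$.
\end{theorem}
\begin{proof}
See \cite[\S9]{Horikawa}.
\end{proof}

It follows that a blowup can record a configuration of curves together with its incidences.

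\begin{lemma}\label{record}
Let $\cC$ be a finite set of smooth connected curves on a smooth projective threefold $V$. There is a sequence of blowups $Y\to V$ at points and smooth curves such that every deformation $Y_t$ of $Y$ induces a deformation $V_t$ of $V$ and deformations $B_t\subset V_t$ of the curves $B\in\cC$, with the following properties.
\begin{enumerate}
\item If two or more curves of $\cC$ pass through a point $x$, then their deformations all pass through a deformation $x_t$ of $x$.
\item If the deformation $(V_t,(B_t)_{B\in\cC})$ is trivial, then $Y_t\cong Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V^0=V$. As long as there is a point $x^j\in V^j$ lying on the strict transforms of two different curves of $\cC$, blow it up to obtain $V^{j+1}$. After finitely many steps, the strict transforms are disjoint. Let $Y$ be the blowup along them.

By Theorem \ref{horikawa}, a deformation of $Y$ comes from deformations $V^j_t$ and $x^j_t$ of all the $V^j$ and $x^j$, together with deformations of the final strict transforms. The final strict transform of $B\in\cC$ embeds in each $V^j$, with image $B^j$. Being an embedding is an open condition, so its deformation embeds in $V^j_t$, with image $B^j_t$, and $B^{j+1}_t$ is the strict transform of $B^j_t$. If $x^j\in B^j$, then $B^{j+1}$ has intersection number one with the exceptional divisor over $x^j$. This number does not depend on $t$, so $x^j_t\in B^j_t$. Every point lying on two curves of $\cC$ is blown up at some stage, so this proves (1).

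For (2), suppose that $V^j_t$ and all the $B^j_t$ are constant. Then $x^j_t$ moves continuously in the intersection of two distinct fixed curves, so it is constant. Hence $V^{j+1}_t$ and all the $B^{j+1}_t$ are constant, and we conclude by induction.
\end{proof}

The next lemma is a form of von Staudt's construction of addition and multiplication by incidences. It is where we use algebraic numbers.

\begin{lemma}\label{staudt}
Let $\Sigma\subset\bP^2(\Qbar)$ be finite. There is a finite set of lines $\cL$ such that each point of $\Sigma$ lies on at least two of them, and every deformation of $\cL$ in which concurrent lines remain concurrent is induced by projective transformations.
\end{lemma}
\begin{proof}
Choose affine coordinates $x,y$ over $\Qbar$ such that $\Sigma\subset\bA^2$. Each coordinate $\alpha$ of a point of $\Sigma$ satisfies an equation $P(\alpha)=Q(\alpha)$, where $P\neq Q$ are polynomials with nonnegative integer coefficients. Compute both sides from $0$, $1$ and $\alpha$ by a sequence of additions and multiplications. Let $R$ be the finite set consisting of $0$, $1$, all the $\alpha$, and the results of all these operations. Let $\cL$ consist of the line at infinity and the lines
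\[ x=a,\qquad y=a,\qquad x+y=a,\qquad y=ax\qquad(a\in R). \]

Given a deformation, apply projective transformations so that the line at infinity and the lines $x=0$, $y=0$ and $x+y=1$ are fixed. The concurrences at infinity and at the origin show that the deformed lines have equations
\[ x=u(a),\qquad y=v(a),\qquad x+y=w(a),\qquad y=\mu(a)x. \]
The concurrences at $(a,0)$ and $(0,a)$ give $u=w=v$. In particular, $u(0)=0$ and $u(1)=1$. The concurrence at $(1,a)$ gives $\mu=u$. If $a$, $b$ and $a+b$ lie in $R$, the concurrence at $(a,b)$ gives $u(a+b)=u(a)+u(b)$. If $a$, $b$ and $ab$ lie in $R$, the concurrence at $(b,ab)$ gives $u(ab)=u(a)u(b)$. Hence $P(u(\alpha))=Q(u(\alpha))$, and $u(\alpha)=\alpha$ by continuity. It follows that $u(a)=a$ for every $a\in R$.
\end{proof}

\begin{proposition}\label{rigidify}
Let $X\subset\bP^4$ be a smooth hypersurface of degree $d\geq2$ defined over $\Qbar$. There is a sequence of blowups $Y\to X$ at points and smooth curves such that $Y$ is rigid.
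\end{proposition}
\begin{proof}
Choose $n\geq6$ and points $s_1,\dots,s_n\in X(\Qbar)$ such that
\begin{enumerate}
\item[(a)] any five of the points span $\bP^4$,
\item[(b)] $X$ is the only hypersurface of degree $d$ containing them, and
\item[(c)] the lines and planes which they span are transverse to $X$.
\end{enumerate}
For large $n$, these conditions hold on a dense open subset of $X^n$. For (c), this follows from Bertini's theorem, because a general line or plane in $\bP^4$ is spanned by points of $X$.

Let $V$ be the blowup of $X$ at the $s_j$, with exceptional planes $E_j$. For $i\in\{1,2\}$ and distinct $j,k\neq i$, let $B_{ijk}\subset V$ be the strict transform of the smooth plane curve $X\cap\langle s_i,s_j,s_k\rangle$. It meets $E_i$ at one point $e_{ijk}$, which is defined over $\Qbar$. Apply Lemma \ref{staudt} to these points to obtain a set of lines $\cL_i$ in $E_i$. Let $\cC$ consist of the curves $B_{ijk}$ and the lines of $\cL_1$ and $\cL_2$, and let $Y\to V$ be given by Lemma \ref{record}.

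Consider a deformation of $Y$ and the induced deformation of $(V,\cC)$. By Theorem \ref{horikawa}, $V_t$ is the blowup of a deformation $X_t$ of $X$ at points $s_{j,t}$. Since $H^2(X,\cO_X)=H^1(X,\cO_X(1))=0$, the line bundle $\cO_X(1)$ and its sections extend, so the $X_t$ form a family of hypersurfaces of degree $d$. By (a), we can choose coordinates depending on $t$ so that $s_{1,t},\dots,s_{5,t}$ are the coordinate points and $s_{6,t}=(1:1:1:1:1)$.

The image of $B_{ijk,t}$ in $\bP^4$ is a smooth curve of degree $d$. By semicontinuity it has $h^0(\cO(1))\leq3$, so it lies in a plane. Its intersection numbers with the exceptional planes show that it passes through $s_{i,t}$, $s_{j,t}$ and $s_{k,t}$. It is therefore the curve
\begin{equation}\label{section}
X_t\cap\langle s_{i,t},s_{j,t},s_{k,t}\rangle.
\end{equation}
The deformation of a line of $\cL_i$ has intersection number $-1$ with $E_{i,t}$, so it is a line in $E_{i,t}$. By Lemmas \ref{record} and \ref{staudt}, there is a projective isomorphism $g_{i,t}:E_i\to E_{i,t}$ taking each line of $\cL_i$ to its deformation. The point $e_{ijk}$ lies on $B_{ijk}$ and on two of these lines. Using Lemma \ref{record} again, we see that $g_{i,t}(e_{ijk})$ is the point where $B_{ijk,t}$ meets $E_{i,t}$.

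We claim that the points $s_{j,t}$ are constant. Fix $i\in\{1,2\}$. The lines through $s_i$ form a $\bP^3$, in which $E_i$ is the plane of lines tangent to $X$. For $j\neq i$, let $a_j\in\bP^3$ be the projection of $s_j$. By (c), the $a_j$ lie in the affine space $\bP^3\setminus E_i$, and by (a), any four of them are affinely independent. The point $e_{ijk}$ is the direction of $a_j-a_k$. The same description holds for $X_t$. Extend $g_{i,t}$ to an isomorphism between the two copies of $\bP^3$, and use it to regard the projections of the $s_{j,t}$ as points $a'_j\in\bP^3\setminus E_i$. Then
\[ a'_j-a'_k=\lambda_{jk}(a_j-a_k) \]
for some nonzero scalars $\lambda_{jk}$. Adding these equations around a triangle shows that the three scalars involved are equal, since no three of the $a_j$ are collinear. So all the $\lambda_{jk}$ are equal, and the two configurations differ by a homothety and a translation.

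Thus the projection from $s_i$ of the labeled configuration $(s_{j,t})_{j\neq i}$ is projectively equivalent to its value at $t=0$. The five points with $j\leq6$ project to a fixed projective frame, so the equivalence is the identity. Taking $i=1$ and $i=2$, we find that the ratios $(x_2:x_3:x_4:x_5)$ and $(x_1:x_3:x_4:x_5)$ of the coordinates of $s_{j,t}$ are constant for $j>6$. These coordinates are all nonzero by (a), so the claim follows.

By (b), we now have $X_t=X$, and hence $V_t=V$. By \eqref{section}, the curves $B_{ijk,t}$ are constant, so $g_{i,t}$ fixes every $e_{ijk}$. Among these points are the directions of the four sides of a quadrilateral with affinely independent vertices, and no three of those directions are collinear. Hence $g_{i,t}$ is the identity, and the lines of $\cL_i$ are constant as well. By Lemma \ref{record}, $Y_t\cong Y$.
\end{proof}

It remains to apply this proposition to a suitable hypersurface.

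\thmsc*

\begin{proof}
Totaro \cite{Totaro13} proves that there is a smooth hypersurface $X\subset\bP^4$ defined over $\Q$ with $Z(X)\neq0$. Let $Y$ be the rigid blowup of $X$ given by Proposition \ref{rigidify}. By the Lefschetz hyperplane theorem and Poincar\'e duality, $X$ is simply connected and has torsion-free cohomology. Both properties are preserved by blowing up a point or a smooth connected curve. Such a blowup adds to $H_2$ a direct summand generated by a contracted curve, and every curve downstairs is the birational image of a curve upstairs. Therefore $Z(Y)\cong Z(X)$.
\end{proof}

\begin{remark}
For infinitely many $d$, Paulsen \cite{Paulsen} constructs smooth hypersurfaces of degree $d$ in $\bP^4$ over $\Q$ on which every curve has degree divisible by $d$. Using these in the proof gives $Z(Y)\cong\Z/d$, so the order of $Z(Y)$ in Theorem \ref{simplyconnected} can be arbitrarily large.
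\end{remark}

\end{document}
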